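\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Br}{\mathrm{Br}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Borel sums of the topological recursion]{Borel sums of the topological recursion: \\ Stokes automorphisms, wall-crossing and topological strings}
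\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the genus expansion $\sum_g \hbar^{2g-2}F_g$ of the topological recursion on smooth spectral curves in $\C^2$ or $(\C^*)^2$, of any degree and genus, which are non-degenerate at infinity. We prove that it is Borel summable in almost every direction, with Borel singularities at periods of $y\,\dd x$. We also establish: (1) the convergence of the Eynard--Mari\~no sum over filling fractions, once its terms are Borel summed; (2) the form of the Stokes automorphisms conjectured by Gu, Iwaki and Mari\~no; (3) the Kontsevich--Soibelman wall-crossing formula for the Stokes constants. The results apply to the all-genus Gromov--Witten potential of every smooth semi-projective toric Calabi--Yau threefold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The topological recursion of \cite{EO} attaches to a spectral curve multidifferentials $\omega_{g,n}$ and numbers $F_g$. In applications, these are the coefficients of a perturbative series: the $1/N$ expansion of a matrix integral, or the genus expansion of the topological string on a toric Calabi--Yau threefold \cite{BKMP,EO2,FLZ}. The formal theory is well understood. In particular, Borot and Shadrin \cite{BS} classified the solutions of the underlying loop equations by their holomorphic parts, the blobs. But the series diverge in general. In this article, we show that they nevertheless define functions, and we compute how these functions depend on the direction of summation.

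The expected answer is known from physics. The singularities of the Borel transform should be integral periods of $y\,\dd x$ \cite{DMP,CESV}. The Stokes automorphisms should act on the partition function by explicit difference operators \cite{GM,IM}. The constants in these operators should obey the wall-crossing formula of \cite{KS1}; see \cite{DK} and the review \cite{Gu}. For general curves, the bound $|F_g|\le C^g(2g)!$ was proved in \cite{BEG}. The published summability results that we know of concern rational curves: hypergeometric curves \cite{IK} and the resolved conifold \cite{ASTT}, for which $F_g$ is explicit, and the degenerate curves of the Painlev\'e equations \cite{P}. For a mirror curve of positive genus, such as that of local $\mathbb P^2$, the evidence consists of numerical computations and formal solutions of the holomorphic anomaly equations.

For the admissible curves of Definition~\ref{adm}, which have arbitrary degree and genus, we prove:
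\begin{itemize}
\item[$\bullet$] Theorem~\ref{thA}, giving the Borel summability of the free energy and of the partition functions in almost every direction.
\item[$\bullet$] Theorem~\ref{thB}, computing the Stokes automorphisms, as convergent identities between Borel sums.
\item[$\bullet$] Theorem~\ref{thC}, showing that the Stokes constants obey the wall-crossing formula.
\item[$\bullet$] Corollary~\ref{toric}, applying these results to toric Calabi--Yau threefolds.
\end{itemize}

The proof goes through a solution of the loop equations whose blobs are derivatives of a theta function \cite{EM,ABDKS}. We realize it, in each narrow sector of the $\hbar$-plane, as the expansion of a $\bar\partial$-problem, and we compare neighbouring sectors exactly. Several ideas are borrowed. The approach to Borel sums by free fermions and spectral networks is proposed in \cite{CLT,HN}. Our flat connections are smooth substitutes for spectral and exponential networks \cite{GMN,ESW,Kuw}, in the way that Maurer--Cartan solutions replace scattering diagrams in \cite{CLM}. Since we obtain them by a contraction argument, no finiteness or transversality property of a network is needed. The Airy parametrix is used as in \cite{DKMVZ}. The form $\Theta$ is a version of the Malgrange form \cite{Ber}, with a correction for mirror curves. That convergent wall-crossing transformations should produce resurgent series is a proposal of Kontsevich and Soibelman \cite{KS2}.

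One part of the conjectural picture is not proved here: the integrality of the Stokes constants and their identification with Donaldson--Thomas invariants. We do not treat singular curves either.

\section{Loop equations and Borel sums}

\subsection{Setup}

\subsubsection{Spectral curves}
Let $\Sigma$ be a compact connected Riemann surface of genus $\mathfrak g$, with a symplectic basis of cycles $(\mathfrak A,\mathfrak B)$ and two non-constant meromorphic functions $X,Y$. We consider two types of curves.
\begin{itemize}
\item[$\bullet$] \emph{Additive:} $(x,y)=(X,Y)$, and $V$ is $\C$ minus a finite set.
\item[$\bullet$] \emph{Multiplicative:} $(x,y)=(\ln X,\ln Y)$, and $V=\C^*$.
\end{itemize}
We put $\Sigma^\circ=X^{-1}(V)$, and call punctures the points of $\mathbb P^1\setminus V$.

\begin{definition}\label{adm}
The curve is \emph{admissible} if:
\begin{itemize}
\item[(H1)] $\dd y$ is holomorphic on $\Sigma^\circ$, the map $(X,Y)$ embeds $\Sigma^\circ$ in $\C^2$, and the zeroes of $\dd X$ in $\Sigma^\circ$ are simple.
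\item[(H2)] Near each puncture, with local coordinate $w$, any two distinct local determinations $y',y''$ of $y$ as a function of $X$ satisfy $|(y'-y'')\dd x|\ge c\,|\dd w/w|$ for a fixed $c>0$.
\end{itemize}
\end{definition}
The ramification points are the zeroes of $\dd X$ in $\Sigma^\circ$, and $\Br\subset V$ is their image. Generic plane curves of any degree are admissible, and so are generic mirror curves (Section~\ref{S7}). Below, $c$ and $C$ denote positive constants which may change from line to line.

\subsubsection{Loop equations and partition functions}
We write $t=1/\hbar$. Near a ramification point, $\sigma$ is the local involution and $\Phi$ is a primitive of $y\,\dd x$. The symbol $\Res$ stands for the sum of the residues at the ramification points. For a sequence $(W_n)_{n\ge1}$ of symmetric multidifferentials, the loop equations \cite{BEO,BS} require that, as $z$ tends to a ramification point,
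\begin{equation}\label{loop}
\begin{gathered}
W_{n+1}(z,I)+W_{n+1}(\sigma z,I)=O(\dd X),\\
W_{n+2}(z,\sigma z,I)+\sum_{I_1\sqcup I_2=I}W_{1+|I_1|}(z,I_1)\,W_{1+|I_2|}(\sigma z,I_2)=O(\dd X^2).
\end{gathered}
\end{equation}
Let $W_n^\bullet$ be the disconnected correlators, whose cumulants are the $W_n$. Then \eqref{loop} is equivalent to the linear conditions
\begin{equation}\label{loopd}
W^\bullet_{n+1}(z,I)+W^\bullet_{n+1}(\sigma z,I)=O(\dd X),\qquad W^\bullet_{n+2}(z,\sigma z,I)=O(\dd X^2).
\end{equation}
The topological recursion produces the solution $\sum_g t^{2-2g-n}\omega_{g,n}$ in which $\omega_{0,1}=y\,\dd x$, the form $\omega_{0,2}$ is the $\mathfrak A$-normalized fundamental bidifferential, and the other $\omega_{g,n}$ have poles only at the ramification points, no residues and no $\mathfrak A$-periods. With the signs of \cite{BS}, it satisfies the dilaton equation \cite[Theorem 4.7]{EO}
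\begin{equation}\label{dil}
\Res\,\Phi(z)\,\omega_{g,n+1}(z,I)=(2-2g-n)\,\omega_{g,n}(I),\qquad n\ge1,\quad 2g-2+n\ge0.
\end{equation}
For $n=0$ and $g\ge2$, the same formula defines $F_g=\omega_{g,0}$. We also put $\kappa=\Res\,\Phi\,\omega_{1,1}$.

For $\nu,\rho\in\C^{\mathfrak g}$ we define three series in $1/t$:
\begin{gather}
F=\sum_{g\ge2}t^{2-2g}F_g,\qquad
\mathcal Z(t,\nu)=\exp\bigg\{\sum_{g,n}\frac{t^{2-2g-n}}{n!}\Big(\oint_{\nu\cdot\mathfrak B}\Big)^{n}\omega_{g,n}\bigg\},\notag\\
\tau(t,\nu,\rho)=\sum_{k\in\Z^{\mathfrak g}}e^{2\pi\ii(\nu+k)\cdot\rho}\,\mathcal Z(t,\nu+k).\label{tau}
\end{gather}
The sum in $\mathcal Z$ runs over $2g-2+n>0$ and $(g,n)=(0,2)$. Thus $\mathcal Z(t,0)=e^F$, and $\mathcal Z(t,\nu)$ is the partition function with filling fractions shifted by $\nu/t$, stripped of its leading factors. The series $\tau$ is the non-perturbative partition function of \cite{EM}. Its coefficients are entire in $(\nu,\rho)$. The leading one, $\tau_0$, is the theta constant with characteristics $(\nu,\rho)$.

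\subsubsection{Periods}
If a loop $\gamma$ in $\Sigma^\circ$ has $\oint_\gamma\dd x=\oint_\gamma\dd y=0$, then $Z_\gamma=\oint_\gamma y\,\dd x$ is well defined. We identify two such loops when they are homologous in $\Sigma^\circ$ and have the same period. The classes, called charges, form a lattice $\Gamma$ of finite rank. Indeed, the period of a null-homologous loop is $0$ in the additive case and lies in $4\pi^2\Z$ in the multiplicative case. We fix a norm on $\Gamma\otimes\mathbb R$ with $\|\gamma\|\ge1$ for all non-zero charges. If $\gamma$ has class $\mathbf m\cdot\mathfrak A+\mathbf n\cdot\mathfrak B$ in $H_1(\Sigma,\Z)$, we set
$$
\widehat\gamma=tZ_\gamma+2\pi\ii\,\mathbf m\cdot\nu+\mathbf n\cdot\partial_\nu,\qquad \mathcal D_\gamma=(1+\widehat\gamma)\,e^{-\widehat\gamma}.
$$
A direction $\theta$ is \emph{regular} if there is $C$ such that $|\sin(\arg Z_\gamma-\theta)|\ge e^{-C\|\gamma\|}$ whenever $Z_\gamma\ne0$. Almost every direction is regular, by the Borel--Cantelli lemma.

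\subsection{Description of the Borel sums}

For $f=\sum_{n\ge0}f_nt^{-n}$ we write
$$
\mathscr Bf(\zeta)=\sum_{n\ge1}\frac{f_n\,\zeta^{n-1}}{(n-1)!},\qquad \mathsf s_\theta f=f_0+\int_0^{e^{\ii\theta}\infty}e^{-t\zeta}\,\mathscr Bf(\zeta)\,\dd\zeta .
$$
From now on the curve is admissible, and all statements are uniform for $(\nu,\rho)$ in a compact set.

\begin{theorem}\label{thA}
Let $f$ be $F$, $\mathcal Z$ or $\tau$.
\begin{itemize}
\item[(i)] $\mathscr Bf$ converges near $0$. There is $C$ such that, for every $L$, it continues analytically along each path of length $L$ which starts at $0$ and then avoids the finite set $\{Z_\gamma:\|\gamma\|\le CL\}$.
\item[(ii)] If $\theta$ is regular, there is $R$ such that $\mathscr Bf(\zeta)=O(e^{R|\zeta|})$ on the ray $\arg\zeta=\theta$. Hence $\mathsf s_\theta f$ is holomorphic for $\re(e^{\ii\theta}t)>R$.
\item[(iii)] For $R$ large enough, \eqref{tau} holds between the Borel sums in this half-plane, and the series over $k$ converges absolutely.
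\end{itemize}
\end{theorem}

\begin{theorem}\label{thB}
Let $\theta<\theta'\le\theta+\pi/2$ be regular. There are constants $a_\gamma$, vanishing unless $\theta<\arg Z_\gamma<\theta'$ and $\|\gamma\|\le C|Z_\gamma|$, such that
$$
\mathsf s_{\theta'}\mathcal Z=\mathfrak S_{\theta,\theta'}\,\mathsf s_\theta\mathcal Z,\qquad \mathfrak S_{\theta,\theta'}=\exp\Big(\sum_{\gamma}a_\gamma\,\mathcal D_\gamma\Big).
$$
The right-hand side is expanded according to the total charge. This expansion converges absolutely for large $t$ in every closed subsector of $\{\re(e^{\ii\theta}t)>0,\ \re(e^{\ii\theta'}t)>0\}$. The constant $C$ depends only on the curve.
\end{theorem}

By a \emph{family} we mean a holomorphic family of admissible curves, with parameter $q$, such that $V$, the covering near the punctures and the cardinality of $\Br$ are constant. We also require that $\partial_q(y\,\dd x)$, taken at fixed $X$, has at most simple poles over the punctures. The lattices $\Gamma$ are identified by parallel transport.

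\begin{theorem}\label{thC}
In a family, the automorphism $\mathfrak S_{\theta,\theta'}$ is locally constant up to central terms. Precisely, let $(q_0,\theta_0,\theta_0')$ satisfy the assumptions of Theorem~\ref{thB} and let $L>0$. For all triples $(q,\theta,\theta')$ which satisfy them and are close enough to $(q_0,\theta_0,\theta_0')$, one can take the same constant $C$, and the same $a_\gamma$ for every $\gamma$ with $\|\gamma\|\le L$ and $(\mathbf m,\mathbf n)\neq0$.
\end{theorem}

\begin{remark}
The $a_\gamma$ are unique once charges with the same $\widehat\gamma$ are grouped, as one sees by comparing the dominant exponentials in two expansions. With $\langle\gamma,\gamma'\rangle=\mathbf m\cdot\mathbf n'-\mathbf n\cdot\mathbf m'$, one has (cf.\ \cite{DK})
$$
[\mathcal D_\gamma,\mathcal D_{\gamma'}]=2\pi\ii\,(-1)^{\langle\gamma,\gamma'\rangle}\langle\gamma,\gamma'\rangle\,\mathcal D_{\gamma+\gamma'} .
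$$
Hence $\mathfrak S_{\theta,\theta''}=\mathfrak S_{\theta',\theta''}\mathfrak S_{\theta,\theta'}$, and $\mathfrak S_{\theta,\theta'}$ is an ordered product of factors attached to the rays. Theorem~\ref{thC} says that this product is unchanged when rays cross inside the sector, which is the wall-crossing formula of \cite{KS1}. The charges with $(\mathbf m,\mathbf n)=0$ are central and never arise in a bracket, so they play no part in it. A ray with $a_{k\gamma}=\Omega/(2\pi\ii k^2)$ gives the dilogarithmic operator of \cite{IM}.
\end{remark}

\section{Flat connections attached to the curve}\label{S3}

\subsection{Chords}
We give $V$ a conformal metric equal to $|\dd w/w|$ near each puncture. A \emph{chord} over a point of $V$ is a path $s$ in $\Sigma^\circ$, from a point $z'$ to a point $z$ of its fibre, with $\int_s\dd x=0$. Its action $Z_s=\int_sy\,\dd x$ does not depend on the determination of $y$. We identify homologous chords which have the same ends and the same action. Chords can be concatenated. Over $V\setminus\Br$ they form a covering space, on which $\dd Z_s=(\int_s\dd y)\,\dd x$.

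A chord is \emph{neutral} if $\int_s\dd y=0$. By (H1) it is then closed. So the neutral chords at a point form the group $\Gamma$, and they commute with all chords. For the other chords, outside any fixed neighbourhood of $\Br$,
\begin{equation}\label{gap}
|\dd Z_s|\ge c,\qquad\text{and the direction of $\dd Z_s$ has bounded derivative,}
\end{equation}
uniformly in $s$. On compact sets this follows from (H1). Near a puncture it follows from (H2), since $\dd Z_s/\dd\ln w$ is one of finitely many Puiseux series (additive case) or has bounded derivative in $\ln w$ (multiplicative case).

Let $K^{1/2}$ be the spin bundle of $\Sigma$ with zero characteristic. Over $V\setminus\Br$, the bundle $E=X_*K^{1/2}$ has a flat connection $\dd$ for which the sections $\sqrt{\dd X}$ on the sheets are flat. Let $\mathfrak a$ be the bundle of algebras whose elements are the sums
$$
\alpha=\sum_s\alpha_s\,e_s,\qquad\alpha_s\in\mathrm{Hom}(K^{1/2}_{z'},K^{1/2}_z).
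$$
The symbols $e_s$ are flat, and they multiply by concatenation, the product being $0$ if the ends do not match. A form on $\Sigma^\circ$ is viewed as a diagonal $\mathfrak a$-valued form, carried by the constant chords. We denote by $\ev:\mathfrak a\to\mathrm{End}\,E$ the map $e_s\mapsto1$, when it converges. The neutral part of the trace,
$\tr_0\alpha=\sum_{\gamma\in\Gamma}\big(\sum_z\alpha_{(\gamma\text{ at }z)}\big)e_\gamma$,
vanishes on commutators.

\subsection{The model at the branch points}\label{airy}
Fix a direction $\vartheta$, and let $t$ be large in the sector $\mathbb S_\vartheta=\{|\arg t-\vartheta|<\pi/8\}$. Around each $b\in\Br$ choose small discs $U'_b\Subset U_b\Subset U_b''$. Near each point $p$ over $b$, fix a determination of $y$ and let $\Phi=\int_py\,\dd x$.

Suppose that $p$ is ramified. Then $\Phi=\bar\Phi(X)+\frac23\varsigma^3$, where $\varsigma$ is an odd local coordinate on $\Sigma$, and $\xi=\varsigma^2$ is a coordinate on $V$. Let $d_k$, $k\in\Z/3$, be the unit vectors along which $e^{\ii\vartheta}\xi^{3/2}$ is real. Let $\Delta_k$ be the sector from $d_k$ to $d_{k+1}$, widened by $\pi/12$ on both sides; it is convex. For each of the two sheets $z$ over $\Delta_k$, the Airy equation $f''=t^2\xi f$ has exactly one solution $f_z\sim\xi^{-1/4}e^{2t\varsigma^3/3}$ in $\Delta_k$. Define $2\times 2$ matrices by their rows:
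$$
\mathsf A_k=\big((f_z,\,t^{-1}f_z')\sqrt{\dd X}\big)_z,\qquad \mathsf A_\infty=\big((1,\varsigma)\,\xi^{-1/4}\sqrt{\dd X}\big)_z .
$$
The columns of $\mathsf A_\infty$ form a holomorphic frame of the direct image of $K^{1/2}$ near $p$. We use the following classical properties of Airy functions.
\begin{itemize}
\item[$\bullet$] The matrix $e^{-2t\varsigma^3/3}\mathsf A_k$ and its inverse are $O(|t|^{1/6})$ for bounded $\xi\in\Delta_k$. For $\xi\ne0$ it has an expansion $\widehat{\mathsf A}=\mathsf A_\infty+O(1/t)$, independent of $k$, whose coefficients are meromorphic at $p$.
\item[$\bullet$] On $\Delta_{k-1}\cap\Delta_k$ we have $\mathsf A_k=(1+N_k)\mathsf A_{k-1}$, where $N_k$ is flat and independent of $t$. It has a single non-zero entry, going from the sheet which is recessive along $d_k$ to the other one.
\end{itemize}
We regard $N_k$ as an element of $\mathfrak a$, carried by the short chord through $p$. The action of this chord is the branch $\varphi_k$ of $\frac43\xi^{3/2}$ such that $e^{\ii\vartheta}\varphi_k>0$ along $d_k$. On $\Delta_{k-1}\cup\Delta_k$ we have $|\arg(\xi/d_k)|\le3\pi/4$, so that
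\begin{equation}\label{mono}
|e^{-t\varphi_k}|\ \text{ is non-increasing in the direction $d_k$.}
\end{equation}

Identifying the flat sections over the three sectors by means of the $1+N_k$ gives a plane $L_p$, dual to the space of Airy functions, with maps $\jmath_k:L_p\to E|_{\Delta_k}$. The $\mathsf A_k$ define a single holomorphic isomorphism $\mathsf A(\xi):\C^2\to L_p$. The $N_k$ become nilpotent endomorphisms of $L_p$ with distinct kernels, hence a basis of $\mathfrak{sl}(L_p)$. Over $\Delta_k$, the matrices $N_k$ and $N_{k+1}$ are multiples of the two off-diagonal matrix units, and $H_k=[N_k,N_{k+1}]$ is diagonal. If $p$ is unramified, $L_p$ is the line of flat sections, $\bar\Phi=\Phi$ and $\mathsf A=\mathsf A_\infty=\sqrt{\dd X}$.

We interpolate between the $\jmath_k$ by $\jmath=(1+\chi_kN_k)\jmath_{k-1}$, where $\chi_k(\arg\xi)$ passes from $0$ to $1$ within an angle $\pi/48$ of $d_k$. Through $\jmath$, we extend $E$ and $\mathfrak a$ over $b$ as the constant bundles
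$$
\bigoplus_pL_p\qquad\text{and}\qquad\bigoplus_{s:\,p'\to p\ \text{over }b}\mathrm{Hom}(L_{p'},L_p)\,e_s .
$$
Let $\chi$ be a cut-off function equal to $1$ on the $U_b'$ and supported in the $U_b$. The \emph{model connection} is
$$
D=\dd-\chi\sum_{p,k}\dd\chi_k\,N_k .
$$
It is the trivial connection on the constant bundles over $U_b'$. Its curvature $\mathsf F_0=-\dd\chi\wedge\sum\dd\chi_k\,N_k$ is supported where $e^{-t\varphi_k}$ is exponentially small.

\subsection{Norms}
Let $\mathsf H=H^1_c(\Sigma^\circ,\C)$. We represent $u\in\mathsf H$, linearly, by a closed compactly supported form $\eta_u$ vanishing over the $U_b''$. We also write $\dd y=\dd\tilde y+\mu$, where $\tilde y$ is a smooth function equal to $y$ over the $U_b''$. In the additive case we take $\tilde y=y$ and $\mu=0$. In the multiplicative case we take $\tilde y$ compactly supported, so that $\mu$ is bounded.

Choose finitely many closed bounded $1$-forms $\beta$, vanishing over the $U_b''$, which include $\mu$ and a basis of the $\eta_u$, and which span $H^1(\Sigma^\circ)$. Put $\ell(s)=\sum_\beta|\int_s\beta|$. Let $\langle X\rangle$ be the distance to a large compact part of $V$. Cut $V$ into simply connected cells $Q$, periodically in the cylindrical ends, with $\Br$ among the vertices. For $\mathfrak a$-valued forms and $\epsilon>0$ we set
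\begin{equation}\label{norm}
\|\alpha\|=\|\alpha\|_{t,\epsilon}=\sum_Q\ \sum_{s\text{ over }Q}\ \sup_Q\ |\alpha_s|\,\exp\big\{-\re(tZ_s)+\epsilon|t|\,(\ell(s)+\langle X\rangle)\big\}.
\end{equation}
For a series $v=\sum_\gamma v_\gamma e_\gamma$ with constant coefficients, $\|v\|=\sum_\gamma|v_\gamma|e^{-\re(tZ_\gamma)+\epsilon|t|\ell(\gamma)}$. These norms are submultiplicative. All forms are continuous, and $D$ is taken in the sense of distributions. The usual homotopy formulae hold for continuous forms with continuous differential, by regularization.

\begin{definition}
A form or series, independent of $t$, is \emph{small} on an open sector if there are $\epsilon,c>0$ such that its norm is at most $e^{-c|t|}$ for all large $t$ in the sector.
\end{definition}
For instance, $\mathsf F_0$ is small on $\mathbb S_\vartheta$. If $v$ is small on a sector containing the direction $\vartheta'$, then $v_0=0$ and there is $\epsilon_0>0$ such that
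\begin{equation}\label{cone}
|v_\gamma|\le e^{C\|\gamma\|},\qquad v_\gamma\ne0\ \Longrightarrow\ \re(e^{\ii\vartheta'}Z_\gamma)\ge2\epsilon_0\|\gamma\| .
\end{equation}
The first bound is obtained by fixing $t$. For the second, letting $t\to\infty$ gives $\re(tZ_\gamma)\ge|t|(c+\epsilon\ell(\gamma))$ throughout the open sector, and $\ell(\gamma)+|Z_\gamma|$ is a norm on $\Gamma\otimes\mathbb R$.

\subsection{The linear problem}
If $v$ has coefficients in $\mathsf H$, we write $\eta_v=\sum_\gamma\eta_{v_\gamma}e_\gamma$. The next lemma says that, up to small errors, the cohomology of $D$ is that of $\Sigma^\circ$.

\begin{lemma}\label{lin}
There is $c_1>0$ with the following property. For every small $\epsilon'>0$ there are linear operators $h$ and $\pi$, independent of $t$, such that for $\epsilon$ small enough and $t\in\mathbb S_\vartheta$ large,
\begin{align*}
\|h\alpha\|+\|\pi\alpha\|&\le e^{\epsilon'|t|}\big(\|\alpha\|+\|D\alpha\|\big),\\
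\|\alpha-Dh\alpha-\eta_{\pi\alpha}\|&\le e^{-c_1|t|}\|\alpha\|+e^{\epsilon'|t|}\|D\alpha\| .
\end{align*}
Here $\alpha$ is either a $1$-form, or a $2$-form with $\int_V\tr_0\alpha=0$. The series $\pi\alpha$ has coefficients in $\mathsf H$, and is zero for $2$-forms.
\end{lemma}

\begin{proof}
Call a term negligible if it is bounded by $e^{-c|t|}\|\alpha\|+e^{C\epsilon'|t|}\|D\alpha\|$, with $c,C$ independent of $\epsilon'$. It suffices to prove the lemma with such errors and with $C\epsilon'$ in the first bound.

\smallskip
\noindent\textbf{1} $\bullet$ \emph{Local primitives.} We construct $h_1\alpha$ such that $\alpha-Dh_1\alpha$ is negligible on a neighbourhood $O$ of $b$ independent of $\epsilon'$. Over $U_b'$, the operator $D$ is the ordinary differential on each summand $\mathrm{Hom}(L_{p'},L_p)e_s$, so we treat the summands separately.

Give $L_p$ the norm $|l|_X=\max_z|(\jmath l)_z\,e^{-2t\varsigma^3/3}|$, without the exponential if $p$ is unramified. Over $\Delta_k$, replacing $\jmath$ by $\jmath_k$ changes it by a bounded factor. A segment in the coordinate $\xi$ changes sector a bounded number of times. Hence, within distance $r$ of $b$,
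\begin{equation}\label{lip}
|l|_X\le C\exp\big(C|t|\sqrt r\,|X-X'|\big)\,|l|_{X'} .
\end{equation}
Up to a bounded factor, the weighted size of our summand in \eqref{norm} is its operator norm times $\exp\{-\re(t\bar Z_s)+\epsilon|t|\ell(s)\}$. Here $\bar Z_s$ is the mean action of the corresponding chords over $X$, and $\dd\bar Z_s=(\int_s\dd y+O(r))\dd x$.

Suppose that $s$ is not neutral, so that $|\int_s\dd y|\ge c$. Let $\mathsf v$ be the constant unit vector field in the coordinate $x$ with $e^{\ii\vartheta}\mathsf v\int_s\dd y>0$, and let $\mathsf f_a$ be the flow of $-\mathsf v$. Cartan's formula gives
\begin{equation}\label{cartan}
\alpha=\dd h_1\alpha+h_1\dd\alpha+\mathsf f_r^*\alpha,\qquad h_1=\int_0^r\mathsf f_a^*\,\iota_{\mathsf v}\,\dd a .
\end{equation}
If $r$ is small, \eqref{lip} shows that the weight decreases along $\mathsf v$ at a rate at least $c|t|$, up to a bounded factor. So $h_1$ is bounded and $\mathsf f_r^*\alpha$ is negligible.

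Suppose that $s$ is neutral. Then $p=p'$ and $\bar Z_s$ is constant. On the scalar part of $\mathrm{End}\,L_p$ we use the radial homotopy. There remains $\mathfrak{sl}(L_p)$. On $\Delta_k$ its norm is equivalent to the weighted $\ell^1$-norm in the basis $N_k,H_k,N_{k+1}$, with weights $|e^{-t\varphi_k}|$, $1$ and $|e^{-t\varphi_{k+1}}|=|e^{t\varphi_k}|$.

Let $\alpha$ be a $2$-form. Cut it off outside a fixed disc, and split it by a partition of unity subordinate to the $r'$-neighbourhoods of the $\Delta_k$. For the component $fN_k$ of the $k$-th piece, take the primitive
$\big(\int_0^\infty\iota_{d_k}f(\xi-ad_k)\,\dd a\big)N_k$.
Do the same for $H_k$, and for $N_{k+1}$ with the direction $d_{k+1}$. These primitives are still supported in the $r'$-neighbourhood of $\Delta_k$. By \eqref{mono} and \eqref{lip}, we get an exact primitive $h_1\alpha$ of norm at most $Ce^{Cr'|t|}\|\alpha\|$. We take $r'=\epsilon'$.

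Let $\alpha$ be a $1$-form. Then $\alpha'=\alpha-h_1\dd\alpha$ is closed on a fixed disc $|\xi|\le r$. It has a unique primitive $\lambda$ such that $\tr(N_k\lambda(rd_k))=0$ for $k=0,1,2$. Let $\xi\in\Delta_{k-1}\cup\Delta_k$ with $|\xi|\le r/10$. Join it to $rd_k$ by the broken line through $\xi+rd_k/2$. On this line $|e^{-t\varphi_k}|$ is largest at $\xi$: on the first segment by \eqref{mono}, and on the second by a direct estimate. Hence
$$
|\tr(N_k\lambda(\xi))|\le C\,|e^{-t\varphi_k(\xi)}|\,\|\alpha'\| .
$$
On $\Delta_k$, these inequalities for $k$ and $k+1$ bound the two off-diagonal components of $\lambda$ with the correct weights. At $\xi=0$, the three inequalities bound $\lambda(0)$. Radial integration of $\tr(H_k\alpha')$ then bounds the diagonal component. So $h_1\alpha=\lambda$ has the required properties on $|\xi|\le r/10$.

\smallskip
\noindent\textbf{2} $\bullet$ \emph{Cutting off.} Let $\chi'$ be supported in the sets $O$ and equal to $1$ on a union $O'$ of smaller discs. Put $\alpha_1=(1-\chi')\alpha-\dd\chi'\wedge h_1\alpha$. Then
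$$
\alpha-D(\chi'h_1\alpha)-\alpha_1=\chi'(\alpha-Dh_1\alpha),\qquad D\alpha_1=(1-\chi')D\alpha-\dd\chi'\wedge(\alpha-Dh_1\alpha)
$$
are negligible. In degree $2$, so is $\int\tr_0\alpha_1$. It remains to treat $\alpha_1$, which vanishes on $O'$. At a fixed distance from $\Br$, the operator $D-\dd$ has norm at most $e^{-c|t|}$. We may therefore work with $\dd$, which preserves the decomposition by chords.

\smallskip
\noindent\textbf{3} $\bullet$ \emph{Non-neutral chords.} On the space of these chords we apply \eqref{cartan} to the unit vector field $\mathsf v$ along the gradient of $\re(e^{\ii\vartheta}Z_s)$. We take the time $r$ so short that all supports stay away from $\Br$. By \eqref{gap}, the flow has bounded derivative, and for small $\epsilon$ the weight decreases along $\mathsf v$ at a rate at least $c|t|$. The flow takes a cell into a bounded number of cells. So the homotopy is bounded and the remainder is negligible.

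\smallskip
\noindent\textbf{4} $\bullet$ \emph{Neutral chords.} The coefficient of each $e_\gamma$ is an exponentially decreasing form on $\Sigma^\circ$. Integration from infinity in the cylindrical ends reduces such forms to forms with a fixed compact support. The Poincar\'e lemma with compact supports on a finite cover then gives a homotopy
$1=\dd h_2+h_2\dd+\Pi$
with operators of norm $O(e^{C\epsilon|t|})$. In degree $1$, the map $\Pi$ has values in $\{\eta_u\}$, and this defines $\pi$. In degree $2$, it is the integral times a fixed form vanishing over the $U_b''$, so $\Pi\alpha_1$ is negligible.

Finally, we pull this identity back by a smooth self-map of $\Sigma^\circ$ which is the identity outside $X^{-1}(O')$, preserves each component of $X^{-1}(O')$, and is constant near each point over $\Br$. This changes neither $\alpha_1$ nor $\Pi\alpha_1$. Near each $p$ the primitive becomes zero or a constant scalar on $L_p$, so it extends over $b$, and $D$ agrees with $\dd$ on it there.
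\end{proof}

\subsection{Existence and comparison}
For a small series $v$ with coefficients in $\mathsf H$, let $\mathsf T_v$ be the automorphism $e_s\mapsto\exp(-\int_s\eta_v)\,e_s$, and put $A^v=\eta_v+\mathsf T_vA$. Since $(D+\ad\eta_v)\mathsf T_v=\mathsf T_vD$ and $\mathsf T_v\mathsf F_0=\mathsf F_0$, the connection $D+A^v$ is flat whenever $D+A$ is.

\begin{proposition}\label{flat}
\emph{(i)} There is a $1$-form $A$, small on $\mathbb S_\vartheta$, such that $D+A$ is flat.

\noindent\emph{(ii)} Let $A,A'$ be small on an open subsector, with $D+A$ and $D+A'$ flat. There are $v$ and $g$ such that $v$, $g-1$ and $Dg$ are small on this subsector, and $D+A'=g^{-1}(D+A^v)g$.
\end{proposition}

\begin{proof}
We take $\epsilon'$ much smaller than $c_1$ and than the decay rates of the data, and then $\epsilon$ small. The iterations below do not involve $t$, so their limits satisfy the estimates for all large $t$ at once.

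(i) Start from $A=0$, and repeatedly replace $A$ by $A-h\mathsf F$, where $\mathsf F=\mathsf F_0+DA+A\wedge A$. We always have $\int\tr_0\mathsf F=\int\dd\tr_0A=0$. The new curvature is
$$
(\mathsf F-Dh\mathsf F)-[A,h\mathsf F]+h\mathsf F\wedge h\mathsf F .
$$
By Lemma~\ref{lin} and induction, its norm is at most $\frac12\|\mathsf F\|$, and $\|A\|\le2e^{\epsilon'|t|}\|\mathsf F_0\|$ at every step. So the iteration converges to a small flat connection.

(ii) Let $\mathcal E=Dg+A^vg-gA'$. Since both connections are flat, $D\mathcal E=-A^v\wedge\mathcal E-\mathcal E\wedge A'$. Start from $g=1$ and $v=0$, and repeatedly replace $(g,v)$ by $(g-h\mathcal E,\,v-\pi\mathcal E)$. For $\|v\|,\|v'\|\le1$ and $t$ large we have
$\|\mathsf T_vA-\mathsf T_{v'}A\|_{t,\epsilon}\le C\|A\|_{t,2\epsilon}\|v-v'\|$.
As long as $g-1$ and $v$ stay exponentially small, we get $\|D\mathcal E\|\le e^{-c|t|}\|\mathcal E\|$, and the new error is
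$$
\mathcal E-Dh\mathcal E-\eta_{\pi\mathcal E}+O\big(e^{-c|t|}\|\mathcal E\|\big).
$$
Its norm is at most $\frac12\|\mathcal E\|$. By induction $\|g-1\|+\|v\|\le4e^{\epsilon'|t|}\|A-A'\|$, and the iteration converges to a solution of $\mathcal E=0$. This equation shows that $Dg$ is small.
\end{proof}

\subsection{Change of direction}\label{change}
Let $\vartheta_j=\vartheta_0+j\pi/16$ for $j\in\Z/32$. For each $\vartheta_j$ we have a model $D_j$ and a flat connection $D_j+A_j$. Two consecutive models have the same $L_p$, $\jmath_k$ and $N_k$, and differ only by their angular cut-offs $\chi_k$ and $\chi_k^+$. The matrix $1+\chi\sum(\chi_k^+-\chi_k)N_k$ is an isomorphism between their bundles, equal to the identity of $\bigoplus L_p$ near $b$. It is bounded for \eqref{norm}, and it turns $D_{j+1}$ into $D_j+\dd\chi\sum(\chi_k^+-\chi_k)N_k$. The last term is small on $\mathbb S_{\vartheta_j}\cap\mathbb S_{\vartheta_{j+1}}$. After this identification, Proposition~\ref{flat}(ii) gives $v_j$ and $g_j$ such that
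\begin{equation}\label{gauge}
D_{j+1}+A_{j+1}=g_j^{-1}\big(D_j+A_j^{v_j}\big)g_j .
\end{equation}

\section{Variational formulae}\label{S4}

We now attach to a small flat connection $D+A$ a $1$-form on the space of parameters $(t,u)$, with $u\in\mathsf H$. The exterior derivative on this space is denoted by $\delta$. We put
$$
2\pi\ii\,\nu=\oint_{\mathfrak A}\eta_u,\qquad-2\pi\ii\,\rho=\oint_{\mathfrak B}\eta_u,\qquad
\mathsf e_\gamma(t,u)=e^{-tZ_\gamma-2\pi\ii(\mathbf m\cdot\nu-\mathbf n\cdot\rho)} .
$$
A small series $v$ defines a function $v(t,u)=\sum v_\gamma\mathsf e_\gamma$. Until \S~\ref{endA}, $u$ stays in a compact subset of $\{\tau_0(\nu,\rho)\ne0\}$, and $t$ is large in a closed subsector.

\subsection{Twisted connections}
Let $\tilde\Phi$ be a smooth function supported over the $U''_b$ and equal to $\Phi$ over the $U_b$. The form $\tilde\lambda=\tilde y\,\dd x-\dd\tilde\Phi$ vanishes over the $U_b$. Define an automorphism $\mathsf T$ and a derivation $\mathsf N$ of $\mathfrak a$ by
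$$
\mathsf Te_s=\exp\Big\{-t\big(Z_s-\tilde\Phi(z)+\tilde\Phi(z')\big)-\int_s\eta_u\Big\}e_s,\qquad \mathsf Ne_s=\Big(\int_s\mu\Big)e_s .
$$
Over $U_b$, both act by scalars on each summand $\mathrm{Hom}(L_{p'},L_p)e_s$. So they extend over $b$, with $\mathsf TN_k=N_k$ and $\mathsf NN_k=0$. We set
$$
\mathcal A=t\tilde\lambda+\eta_u+\mathsf TA,\qquad \nabla=D+\ev\mathcal A,\qquad \mathsf M=\mathsf N\mathcal A-\mu .
$$
From $\dd Z_s=(\tilde y(z)-\tilde y(z')+\int_s\mu)\,\dd x$ we obtain
$$
\widetilde D:=\mathsf T\,(D+\ad A)\,\mathsf T^{-1}=D+\ad\mathcal A+t\,\dd x\wedge\mathsf N .
$$
We also have $\dd\tilde\lambda=\dd x\wedge\mu$ and $[D,\mathsf N]=\ad\mu$. Applying $\mathsf T$ and $\mathsf{TN}$ to the equation $\mathsf F_0+DA+A\wedge A=0$ therefore gives
\begin{equation}\label{curv}
\mathsf F_0+D\mathcal A+\mathcal A\wedge\mathcal A=-t\,\dd x\wedge\mathsf M,\qquad\widetilde D\mathsf M=0 .
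\end{equation}
In the additive case $\mathsf N=\mathsf M=0$, and $\nabla$ is flat.

\subsection{The holomorphic frame}\label{frame}
We extend $E$ over the punctures as $X_*K^{1/2}\otimes\mathcal O(\infty)$. Since $\tau_0\ne0$, the line bundle $(K^{1/2},\bar\partial+\eta_u^{0,1})$ has no cohomology. Its direct image is thus a sum of copies of $\mathcal O(-1)$. After the twist by $\mathcal O(\infty)$ it has a global frame $P_u$, which locally depends holomorphically on $u$.

Let $\mathsf B=\bigoplus_pe^{t\bar\Phi}\mathsf A$. Consider the frame $e^{t\tilde\Phi}P_u$ of $E$ away from $\Br$, and the frame $\mathsf B\,\mathsf A_\infty^{-1}P_u$ near $b$. On an annulus in $U_b'$ they differ by a factor $1+O(1/t)$, and we glue them there with a cut-off function. In the resulting frame $\mathsf P$, we have $\nabla^{0,1}=\bar\partial+\mathsf a_1+\mathsf a_2$, where:
\begin{itemize}
\item[$\bullet$] $\mathsf a_1=O(1/t)$ is supported in the annuli and has an asymptotic expansion in $1/t$.
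\item[$\bullet$] $\mathsf a_2=O(e^{-c|t|})$ uniformly on $\mathbb P^1$. Indeed, conjugation by $\mathsf P$ gives the component $A_s$ the factor $e^{-tZ_s-\int_s\eta_u}$, up to powers of $t$ and of $1/w$. These are absorbed by the weight in \eqref{norm}.
\end{itemize}
On $\mathbb P^1$, the operator $\bar\partial$ maps the Sobolev space $W^{1,4}$ onto $L^4$. A Neumann series gives a solution $\mathsf R=1+O(1/t)$ of $(\bar\partial+\mathsf a_1+\mathsf a_2)\mathsf R=0$. It is holomorphic in $(t,u)$ and has an asymptotic expansion in $W^{1,4}$. So $(E,\nabla^{0,1})$ is holomorphically trivial.

Let $\nabla^0$ be the connection for which the global holomorphic sections are flat, and let $J=\nabla-\nabla^0$. This $(1,0)$-form is locally in $L^4$, with polynomial growth at the punctures. Since $\nabla^0$ is flat and $J\wedge J=0$, equation \eqref{curv} gives
\begin{equation}\label{dJ}
\nabla J=-t\,\dd x\wedge\ev\mathsf M .
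\end{equation}

\subsection{The form $\Theta$ and its variations}
Put $\Tr=\tr\circ\ev$, and let $\Tr_0$ be $\tr_0$ followed by $e_\gamma\mapsto1$. Let $\Tr_*\alpha=\sum_s\alpha_s/\int_s\mu$, the sum being over the closed non-neutral chords. For these chords $\int_s\mu\in2\pi\ii\Z\setminus\{0\}$. All three maps vanish on commutators, and $\Tr_*\circ\,\mathsf N=\Tr-\Tr_0$. For a tangent vector $\partial$ to the parameter space we define
\begin{equation}\label{Theta}
2\pi\ii\,\Theta[A](\partial)=\int_V\tr\big(\ev(\partial\mathcal A)\wedge J\big)-\int_V\Tr_*\big(\partial\mathcal A\wedge\mathsf M\big).
\end{equation}
Near the punctures $\tilde\lambda$ is diagonal and of type $(1,0)$, and $\mathsf TA$ decays like a high power of $|w|$. By Cauchy's estimates, so do its derivatives in the parameters. This ensures convergence, and justifies the integrations by parts below.

\begin{lemma}\label{var}
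If $D+A'=g^{-1}(D+A)g$, with $g-1$ and $Dg$ small, there is a small scalar series $v^0$ such that $\Theta[A']=\Theta[A]+t\,\delta\big(v^0(t,u)\big)$.
\end{lemma}

\begin{proof}
Interpolate by $g_r=1+r(g-1)$, and include $r\in[0,1]$ among the parameters. We first show that, for commuting vector fields,
\begin{equation}\label{dTheta}
2\pi\ii\,\big(\partial_1\Theta(\partial_2)-\partial_2\Theta(\partial_1)\big)=-\int\Tr_0(\partial_1\mathcal A\wedge\partial_2\mathcal A).
\end{equation}
We have $\ev\partial_i\mathcal A-\partial_iJ=\partial_i\nabla^0=\nabla^0\mathsf k_i$, where $\mathsf k_i=-\partial_i(\mathsf{PR})(\mathsf{PR})^{-1}$ lies in $W^{1,4}(\mathbb P^1)$. Moreover $\int\tr(\nabla^0\mathsf k_1\wedge\nabla^0\mathsf k_2)=0$ and $\partial_1J\wedge\partial_2J=0$. Expanding, we find that the first integral in \eqref{Theta} contributes $-\int\Tr(\partial_1\mathcal A\wedge\partial_2\mathcal A)$. The second contributes $\int\Tr_*\mathsf N(\partial_1\mathcal A\wedge\partial_2\mathcal A)$, because $\partial_i\mathsf M=\mathsf N\partial_i\mathcal A$. This proves \eqref{dTheta}.

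Next, $\partial_r\mathcal A=\widetilde D\varkappa$ with $\varkappa=\mathsf T\big(g_r^{-1}(g-1)\big)$. The form $\ev\widetilde D\varkappa$ differs from $\nabla\ev\varkappa$ by a $(1,0)$-form. By \eqref{dJ}, the first integral in \eqref{Theta} for $\partial=\partial_r$ equals $t\int\dd x\wedge\Tr(\varkappa\mathsf M)$. By \eqref{curv}, the second equals
$$
\int\Tr_*\widetilde D(\varkappa\mathsf M)=t\int\dd x\wedge(\Tr-\Tr_0)(\varkappa\mathsf M).
$$
Only neutral chords remain in the difference:
$$
\Theta(\partial_r)=t\,\mathsf c_r,\qquad \mathsf c_r=\frac1{2\pi\ii}\int\dd x\wedge\Tr_0(\varkappa\mathsf M).
$$
Since $\varkappa\mathsf M$ is the image under $\mathsf T$ of a small form, $\mathsf c_r$ is the function of $(t,u)$ defined by a small series.

Finally, let $\partial$ be a constant vector field in $(t,u)$. Differentiating the first equation in \eqref{curv} gives $\widetilde D\,\partial\mathcal A=-(\partial t)\,\dd x\wedge\mathsf M$. So \eqref{dTheta} becomes
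$$
\partial_r\Theta(\partial)-\partial(t\mathsf c_r)=\frac1{2\pi\ii}\int\Tr_0\big(\varkappa\,\widetilde D\,\partial\mathcal A\big)=-(\partial t)\,\mathsf c_r .
$$
Hence $\partial_r\Theta(\partial)=t\,\partial\mathsf c_r$, and we take $v^0=\int_0^1\mathsf c_r\,\dd r$.
\end{proof}

Replacing $A$ by $A^v$ pulls $\Theta[A]$ back by the map $u\mapsto u+v(t,u)$. The identification of models in \S~\ref{change} does not affect $\Theta$: it is independent of the parameters, commutes with $\mathsf T$ and $\mathsf N$, and is the identity outside the $U_b$.

To absorb the series $v^0$, we add a coordinate $u^0$ to $u$ and put $\Theta_j=\Theta[A_j]+t\,\delta u^0$. We append to $v_j$ the series given by Lemma~\ref{var} for $g_j$, as its $u^0$-component. Then \eqref{gauge} yields:

\begin{proposition}\label{cocycle}
Near the ray $\arg t=\vartheta_j$ we have $\Theta_{j+1}=\phi_j^*\Theta_j$, where
$$
\phi_j(t,u)=\Big(t,\ u+\sum_{\gamma\ne0}v_{j,\gamma}\,\mathsf e_\gamma(t,u)\Big)
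$$
and the constant vectors $v_{j,\gamma}$ satisfy \eqref{cone} with $\vartheta'=\vartheta_j$.
\end{proposition}

\section{Relation to the topological recursion}\label{S5}

\begin{proposition}\label{expansion}
Let $\mathsf l=u^0+\frac1{2\pi\ii}\int_{\Sigma^\circ}\eta_u\wedge\tilde y\,\dd x$. Every $\Theta_j$ has the asymptotic expansion
$$
\Theta_\infty=\delta\ln\tau+\kappa\,\frac{\delta t}t+\varpi,\qquad\varpi=t\,\delta\mathsf l-2\pi\ii\,\rho\cdot\delta\nu .
$$
\end{proposition}

To prove it, we identify two solutions of the loop equations. We write $\widetilde W_n=W_n-\delta_{n,1}\,t\,y\,\dd x$.

\subsection{A uniqueness lemma}
The loop equations leave the blobs free at each order \cite{BS}. The dilaton equation removes this freedom beyond the leading order.

\begin{lemma}\label{unique}
Let $\widetilde W_n=\sum_{d\ge0}t^{-d}W_n^d$ be symmetric multidifferentials, defined near the ramification points. Assume that $W_n^0-\delta_{n,2}\,\omega_{0,2}$ is holomorphic, and that for $d\ge1$ the poles of $W^d_n$ occur only when a variable is a ramification point. If \eqref{loop} holds, and
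\begin{equation}\label{dilW}
\partial_t\widetilde W_n(I)=\Res\,\Phi(z)\,W_{n+1}(z,I),\qquad n\ge1,
\end{equation}
then the $W_n$ are determined by the $W_n^0$.
\end{lemma}

\begin{proof}
Suppose that two solutions agree at the orders less than $d$, where $d\ge1$, and let $\mathsf w$ be their difference. The form $(y(z)-y(\sigma z))\,\dd x$ has exactly a double zero. The linear equation and the coefficient of $t^{1-d}$ in the quadratic equation thus show that all $\mathsf w_n^d$ are holomorphic.

In the coefficient of $t^{-d}$, the terms which do not involve $\mathsf w^{d+1}$ contain only $\mathsf w^d$ and $W^0$, so they are holomorphic at the ramification point. Hence $\mathsf w_{n+1}^{d+1}(z,I)$ has at most a double pole in $z$. By the linear equation it has no residue. Since $\dd\Phi$ vanishes at the ramification points, \eqref{dilW} gives $-d\,\mathsf w_n^d=\Res\,\Phi\,\mathsf w_{n+1}^{d+1}=0$.
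\end{proof}

\subsection{Correlators of $\tau$}
For $n\ge1$ put
$\omega_n[\nu]=\sum_{g,m\ge0}\frac{t^{2-2g-n-m}}{m!}\big(\oint_{\nu\cdot\mathfrak B}\big)^m\omega_{g,n+m}$.
These forms satisfy \eqref{loop}, as one sees by integrating spectator variables. They satisfy \eqref{dilW} by \eqref{dil}. Likewise $\partial_t\ln\mathcal Z=\Res\,\Phi\,\omega_1[\nu]-\kappa/t$. Define $W_n$ by
$$
\tau\,W_n^\bullet=\sum_{k\in\Z^{\mathfrak g}}e^{2\pi\ii(\nu+k)\cdot\rho}\,\mathcal Z(t,\nu+k)\,\omega_n^\bullet[\nu+k].
$$
The loop and dilaton equations are linear in the products $\mathcal Z\,\omega_n^\bullet$. So the $W_n$ satisfy the assumptions of Lemma~\ref{unique}. The $\mathfrak A$- and $\mathfrak B$-periods of $\widetilde\omega_1[\nu]$ are $2\pi\ii\nu$ and $\partial_\nu\ln\mathcal Z$. It follows that
\begin{equation}\label{periods}
\Res\,\Phi\,\widetilde W_1=\partial_t\ln\tau+\frac\kappa t,\qquad
\oint_{\mathfrak A}\widetilde W_1=\partial_\rho\ln\tau,\qquad
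\oint_{\mathfrak B}\widetilde W_1=\partial_\nu\ln\tau-2\pi\ii\rho .
\end{equation}
The leading term $W_n^0-\delta_{n,2}\omega_{0,2}$ is the $n$-th derivative of $\ln\tau_0$ in $\rho$, contracted with the normalized holomorphic differentials. By Fay's identity \cite{Fay} (see \cite[Section 2.3]{ABDKS} for this form), the $W^0_n$ are the cumulants of the determinants of the Szeg\H o kernel with characteristics $(\nu,\rho)$. In these determinants the diagonal entries are replaced by their regular parts.

\subsection{Determinantal correlators}
Write the asymptotic expansion of the frame $\mathsf{PR}$ as $e^{t\tilde\Phi}\mathsf Q$. The rows of $\mathsf Q=P_u+O(1/t)$ are indexed by the sheets, and its coefficients are holomorphic for $\bar\partial+\eta_u^{0,1}$ away from $\Br$. Near the punctures $\mathsf Q=P_u\mathsf R$. Near $b$ we have $\mathsf Q=\widehat{\mathsf A}\,\mathsf G$, where $\mathsf G=\mathsf A_\infty^{-1}P_u\mathsf R$ is an invertible series with holomorphic coefficients. Put
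$$
\Xi=e^{\int^z(t\,y\,\dd x+\eta_u)}\,\mathsf Q,\qquad
\mathbb K(z,z')=\frac{\big(\Xi(X)\,\Xi(X')^{-1}\big)_{zz'}}{X-X'}\sqrt{\dd X\,\dd X'} .
$$
Following \cite{BE}, let $\mathcal W_n^\bullet=\det\mathbb K(z_i,z_j)$, with the diagonal entries replaced by $\mathcal W_1(z)=(\dd\Xi\,\Xi^{-1})_{zz}$. For $n\ge2$, the cumulant $\mathcal W_n$ is $(-1)^{n-1}$ times the sum over $n$-cycles of the products of $\mathbb K$.

\begin{lemma}\label{ident}
We have $\mathcal W_n=W_n$.
\end{lemma}

\begin{proof}
We check the assumptions of Lemma~\ref{unique}. Let $\widetilde{\mathbb K}$ be $\mathbb K$ without the factor $\exp(t\int_{z'}^zy\,\dd x)$. As a function of $z$, its leading term is a twisted half-differential whose only pole is a simple one at $z=z'$, so it is the Szeg\H o kernel. Hence $\mathcal W_n^0=W_n^0$. Apart from the double pole of $\mathcal W_2^0$, the poles on the diagonals are at most simple, and they are absent by symmetry.

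\emph{Loop equations.} Near $b$ we have $\Xi=\widehat{\mathsf B}\,\mathsf G$, where $\widehat{\mathsf B}=e^{t\Phi}\widehat{\mathsf A}$ is block diagonal. The Airy equation and homogeneity give
$$
\mathsf A^{-1}\partial_\xi\mathsf A=t\begin{pmatrix}0&\xi\\1&0\end{pmatrix},\qquad
t\,\mathsf A^{-1}\partial_t\mathsf A=\tfrac23\,\xi\,\mathsf A^{-1}\partial_\xi\mathsf A+\mathrm{diag}\big(\tfrac16,-\tfrac16\big).
$$
So $\widehat{\mathsf B}^{-1}\partial_X\widehat{\mathsf B}$ and $\widehat{\mathsf B}^{-1}\partial_t\widehat{\mathsf B}$ are holomorphic at $b$. In the matrix defining $\mathcal W^\bullet_{n+2}(z,\sigma z,I)$, the upper $2\times2$ block is the block of $\dd\Xi\,\Xi^{-1}$ at $p$. Add $\mathsf y\,\dd X$ to its two diagonal entries, where $\mathsf y$ is an indeterminate. Conjugate the first two rows and columns by the block of $\widehat{\mathsf B}$, and remove their factors $\sqrt{\dd X}$. All entries are now holomorphic in $X$ at $b$. The coefficients of $\mathsf y^1$ and $\mathsf y^0$ in the determinant give \eqref{loopd}.

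\emph{Dilaton equation.} The matrix $\mathsf U=\mathsf Q^{-1}\partial_t\mathsf Q$ is holomorphic on $\mathbb P^1\setminus\Br$. At $b$, the matrix $\mathsf U+\mathsf Q^{-1}\Phi\,\mathsf Q=\Xi^{-1}\partial_t\Xi$ is holomorphic. By the residue theorem,
$$
\frac{\mathsf U(X)-\mathsf U(X')}{X-X'}=\sum_b\Res_{X''=b}\frac{(\mathsf Q^{-1}\Phi\,\mathsf Q)(X'')\,\dd X''}{(X''-X)(X''-X')} .
$$
This says that $\partial_t\widetilde{\mathbb K}(z,z')=-\Res_{z''}\Phi(z'')\,\widetilde{\mathbb K}(z,z'')\,\widetilde{\mathbb K}(z'',z')$. Thus $\partial_t$ inserts a point in each cycle, which is \eqref{dilW}.

Lemma~\ref{unique} gives the result near the ramification points, hence everywhere by analytic continuation.
\end{proof}

\subsection{Proof of Proposition~\ref{expansion}}
In \eqref{Theta}, the second integral and the terms containing $\partial(\mathsf TA)$ are exponentially small. What remains involves only the diagonal entries of $J$ on a compact set outside the $U_b$. There they have the expansion $t\,\tilde y\,\dd x+\widetilde{\mathcal W}_1$. For $\partial=\partial_t$, Stokes' formula and Lemma~\ref{ident} give
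$$
\Theta_\infty(\partial_t)=-\frac1{2\pi\ii}\int\dd\tilde\Phi\wedge\big(t\,y\,\dd x+\widetilde W_1\big)=\Res\,\Phi\,\widetilde W_1 ,
$$
the integral being taken outside the $U_b$. For a tangent vector $\dot u$, Riemann's bilinear relation gives
$$
\Theta_\infty(\dot u)=t\,\dot{\mathsf l}+\frac1{2\pi\ii}\int\eta_{\dot u}\wedge\widetilde W_1=t\,\dot{\mathsf l}+\dot\nu\cdot\oint_{\mathfrak B}\widetilde W_1+\dot\rho\cdot\oint_{\mathfrak A}\widetilde W_1 .
$$
We conclude by \eqref{periods}.\qed

\section{Analysis in the Borel plane}\label{S6}

We view $\Theta_j$ as the vector of its components. The Borel transform of $\Theta_\infty$ ignores the terms in $t^1$ and $t^0$, which are added back in its Borel sum.

\subsection{Analytic continuation}\label{cont}
Let $\epsilon_0$ be a constant for which all the $v_j$ satisfy \eqref{cone}, and put $\Omega_r=\{Z_\gamma:\epsilon_0\|\gamma\|\le r\}$. Paths $\mathsf p$ are parametrized by arc length.

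\begin{lemma}\label{endless}
$\mathscr B\Theta_\infty$ converges near $0$. It continues, holomorphically in $u$, along every path from $0$ such that $\mathsf p(r)\notin\Omega_r$ for $r\ge\epsilon_0$.
\end{lemma}

\begin{proof}
Let $G_j(\zeta)=\int^\infty e^{t\zeta}\,\Theta_j\,\dd t$. The integral starts at a fixed large point and goes to infinity in the direction $\vartheta_{j-1}$ or $\vartheta_j$. So $G_j$ is holomorphic on $\mathbb H_{j-1}\cup\mathbb H_j$, where $\mathbb H_j=\{\re(e^{\ii\vartheta_j}\zeta)<0\}$. By Proposition~\ref{cocycle} and Taylor's formula, for any $L$ we have on the ray $\vartheta_j$
$$
\Theta_{j+1}=\Theta_j+\sum_\gamma e^{-tZ_\gamma}\,\mathsf D_{j,\gamma}\Theta_j+O(e^{-L|t|}).
$$
The sum is finite, and runs over non-zero charges with $\re(e^{\ii\vartheta_j}Z_\gamma)\ge2\epsilon_0\|\gamma\|$. The $\mathsf D_{j,\gamma}$ are matrix differential operators in $u$, independent of $t$. Therefore, on $\mathbb H_j$,
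\begin{equation}\label{major}
G_{j+1}(\zeta)-G_j(\zeta)=\sum_\gamma\mathsf D_{j,\gamma}G_j(\zeta-Z_\gamma)+\big(\text{holomorphic in }|\zeta|<L\big).
\end{equation}

We claim that $G_j$ continues along every path with $\mathsf p(0)\in\mathbb H_j$ and $\mathsf p(r)\notin\Omega_r$ for all $r$. We use induction on the length, in steps of $\epsilon_0$. The path avoids $0$, so we can cover it by finitely many arcs, each lying in some half-plane $\mathbb H_i$, with consecutive indices. At each change of index we apply \eqref{major}, with $L$ large. If this happens at time $r_1$, it produces finitely many terms $\mathsf D_{i,\gamma}G_i(\mathsf p(r)-Z_\gamma)$. Their argument stays in $\mathbb H_i$ until the time $r_2=r_1+\epsilon_0\|\gamma\|$. Afterwards it avoids $\Omega_{r-r_2}$, since $Z_\gamma+\Omega_{r-r_2}\subset\Omega_r$. The induction hypothesis applies to these terms, and the claim follows.

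The right-hand side of \eqref{major} is holomorphic at $0$. The same argument with $r_1=0$ continues it along the paths of the lemma. Up to sign, its sum over $j$ is the monodromy of $G_0$ around $0$. Now $\int^\infty t^{-n}e^{t\zeta}\,\dd t$ equals $-\frac{\zeta^{n-1}}{(n-1)!}\ln(-\zeta)$ plus an entire function if $n\ge1$, and it is single-valued if $n\le0$. A remainder $O(t^{-N-1})$ contributes a polynomial plus $O(\zeta^{N-1})$. Hence the Taylor series of this monodromy is $-2\pi\ii\,\mathscr B\Theta_\infty$.
\end{proof}

\subsection{Summation}\label{summ}
Let $\theta$ be regular. After a rotation of $t$ and of the periods, we may assume that $\theta=0$. We renumber so that $\vartheta_1<\dots<\vartheta_m$ are the directions in $(-\pi/2,\pi/2)$. Let $t_j$ be the point where the ray $\vartheta_j$ meets the line $\re t=R$. The rays cut the half-plane $\re t\ge R$ into regions $\mathbb X_1,\dots,\mathbb X_{m+1}$, and $\Theta_k$ is defined on $\mathbb X_k$. We change coordinates in each region so that the $\Theta_k$ glue.

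For a series $v=\sum_{\gamma\neq0} v_\gamma\mathsf e_\gamma$, put $|v|_{j,K}=\sum|v_\gamma|\,|e^{-t_jZ_\gamma}|\,e^{K\|\gamma\|}$. Consider the cones
$$
\mathcal C_j=\{\re(t_jZ_\gamma)\ge\epsilon_0R\|\gamma\|\}\ \ (1\le j\le m),\quad\ \mathcal C_0=\{\im Z_\gamma\ge0\},\quad\ \mathcal C_{m+1}=\{\im Z_\gamma\le0\}.
$$

\begin{lemma}\label{split}
Given $K$, for $R$ large there are maps $\psi_k=\mathrm{id}+w_k$ such that $\psi_j=\phi_j\circ\psi_{j+1}$ for $1\le j\le m$. The series $w_k$ is supported in $\mathcal C_{k-1}\cap\mathcal C_k$. At the corners $t_j$ of $\mathbb X_k$, its norms $|w_k|_{j,K}$ tend to $0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Split $v_j=v_j^\uparrow+v_j^\downarrow$ according to whether $\im Z_\gamma<0$ or $\im Z_\gamma>0$. In the first case $\re(tZ_\gamma)$ increases as $t$ moves up the line $\re t=R$, and in the second case it increases as $t$ moves down. Therefore
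$$
w_k=\sum_{j\ge k}v_j^\downarrow-\sum_{j<k}v_j^\uparrow
$$
has the required support, and its norms at the corners of $\mathbb X_k$ are at most $\varepsilon=\sum_j|v_j|_{j,K'}$. It also satisfies $w_j-w_{j+1}=v_j$.

We have $\mathsf e_\gamma\circ(\mathrm{id}+w)=\mathsf e_\gamma\exp(-\oint_\gamma\eta_w)$. Hence, if $C|w|_{j,K'-a}\le a$,
$$
|f\circ(\mathrm{id}+w)-f|_{j,K'-a}\le Ca^{-1}\,|f|_{j,K'}\,|w|_{j,K'-a}.
$$
The same type of bound shows that $\mathrm{id}+w$ can be inverted by iteration. It follows that
$(\mathrm{id}+w_j)^{-1}\circ\phi_j\circ(\mathrm{id}+w_{j+1})=\mathrm{id}+v_j'$,
where $v_j'$ is supported in $\mathcal C_j$ and $\sum_j|v_j'|_{j,K'-a}\le C\varepsilon^2/a$. We start from $K'=K+2$ and repeat, with $a=2^{-n}$ at the $n$-th step. By \eqref{cone}, the initial $\varepsilon$ tends to $0$ as $R\to\infty$. So the errors decrease quadratically, and the compositions of the successive corrections converge to the $\psi_k$.
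\end{proof}

We take $K$ large. Then $w_k(t,u)$ converges and is uniformly small on $\mathbb X_k$, because each $|e^{-tZ_\gamma}|$ in it is largest at a corner. By Proposition~\ref{cocycle}, the forms $\psi_k^*\Theta_k$ glue to a holomorphic form $\Theta^\theta$ on the half-plane.

On the inner regions, $w_k$ decays exponentially. On $\mathbb X_{m+1}$, write $t=(1+a)t_m+\ii a'$ with $a,a'\ge0$. For the charges that occur,
$$
|e^{-tZ_\gamma}|\le|e^{-t_mZ_\gamma}|\,\exp\big(-a\,\epsilon_0R\|\gamma\|-a'\,|\im Z_\gamma|\big).
$$
These charges have $|Z_\gamma|\ge c$, so the regularity of $\theta$ gives $|\im Z_\gamma|\ge e^{-C\|\gamma\|}$. Thus $|t^3e^{-tZ_\gamma}|=O\big(e^{3C\|\gamma\|}|e^{-t_mZ_\gamma}|\big)$. The region $\mathbb X_1$ is similar. For $K$ large, $w_k$ and its first derivatives are therefore $O(t^{-3})$, and $\Theta^\theta$ agrees with the first three terms of $\Theta_\infty$ up to $O(t^{-2})$ on the whole half-plane.

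By Laplace inversion, $\Theta^\theta$ minus its terms in $t^1$ and $t^0$ is the Laplace transform of a continuous function $\varphi(\zeta)=O(e^{R\zeta})$ on $\mathbb R_+$. The function $G=\int^\infty e^{t\zeta}\,\Theta^\theta\,\dd t$ is holomorphic on $\C\setminus\mathbb R_+$, and its jump across $\mathbb R_+$ is $2\pi\ii\varphi$. Since $\Theta^\theta=\psi_1^*\Theta_1$ on the ray $\vartheta_1$, the difference $G-G_1$ has an expression of the form \eqref{major}. So it is holomorphic at $0$, and $G$ continues along all paths avoiding the periods. As no period lies on $\mathbb R_{>0}$, the function $\varphi$ is analytic there. Near $0$ it is given by the monodromy of $G_1$, so it equals $\mathscr B\Theta_\infty$. We have proved that $\Theta_\infty$ is Borel summable and that
\begin{equation}\label{sum}
\mathsf s_\theta\Theta_\infty=\psi_k^*\Theta_k\qquad\text{on }\mathbb X_k .
\end{equation}

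\subsection{End of proof of Theorem~\ref{thA}}\label{endA}
Consider the class of series, holomorphic in the parameters, whose Borel transforms continue as in Lemma~\ref{endless} and have locally uniform exponential bounds in the regular directions. It is stable under products, and under the substitution of series without constant term into convergent power series. For the bounds along a ray this is elementary. For the continuation it is the theorem of Kamimoto and Sauzin \cite[Sections 4--5]{KaS}. It states that substitution preserves continuability with respect to a discrete filtered set which is stable under sums, with estimates that are uniform on bounded families. It applies here because $\Omega_r+\Omega_{r'}\subset\Omega_{r+r'}$.

By Proposition~\ref{expansion}, $\partial_t\ln\tau=\Theta_\infty(\partial_t)-\kappa/t$ belongs to the class. Integration in $t$ divides the Borel transform by $-\zeta$, and $0\in\Omega_r$. So $\ln(\tau/\tau_0)$ and $\tau$ belong to the class wherever $\tau_0\ne0$.

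Near a point where $\tau_0=0$, the coefficients of $\tau$ are equal to their means over small circles avoiding $\{\tau_0=0\}$. So $\tau$ belongs to the class for all $(\nu,\rho)$. The same then holds for
\begin{equation}\label{fourier}
\mathcal Z(t,\nu+k)=\int_{[0,1]^{\mathfrak g}}e^{-2\pi\ii(\nu+k)\cdot\rho}\,\tau(t,\nu,\rho)\,\dd\rho ,
\end{equation}
with an abscissa $R$ independent of $k$, and for $F=\ln\mathcal Z(t,0)$. This proves (i) and (ii). Part (iii) is the Fourier expansion of $e^{-2\pi\ii\nu\cdot\rho}\,\mathsf s_\theta\tau$, which is holomorphic and periodic in $\rho$.\qed

\subsection{Proof of Theorem~\ref{thB}}\label{prB}
Let $\psi_k$ and $\psi_k'$ be the maps of Lemma~\ref{split} for $\theta$ and $\theta'$, both indexed like the $\Theta_k$. The series $\phi=\psi_k^{-1}\circ\psi_k'$ is the same for all regions that meet the intersection of the two half-planes. The charges in $\phi$ therefore satisfy $\re(tZ_\gamma)\ge0$ on the whole intersection, which means that $\theta<\arg Z_\gamma<\theta'$. Using a ray $\vartheta_j$ near the bisector, we see that $\phi-\mathrm{id}$ satisfies \eqref{cone}, with a cone constant depending only on the curve. So it converges for large $t$ in closed subsectors of the intersection.

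By \eqref{sum} we have $\mathsf s_{\theta'}\Theta_\infty=\phi^*\mathsf s_\theta\Theta_\infty$. With Proposition~\ref{expansion}, this reads
\begin{equation}\label{exact}
\delta\ln\frac{\mathsf s_{\theta'}\tau}{\phi^*\mathsf s_\theta\tau}=\phi^*\varpi-\varpi .
\end{equation}
Hence $\phi$ preserves the constant form $\delta\varpi=\delta t\wedge\delta\mathsf l-2\pi\ii\,\delta\rho\wedge\delta\nu$.

Write $\phi^*=\exp\mathcal V$, where $\mathcal V=\sum_\gamma\mathsf e_\gamma\mathcal V_\gamma$ is a formal series supported in the same cone, and the $\mathcal V_\gamma$ are constant vectors with no $t$-component. Group the finitely many charges of the cone which give the same function $\mathsf e_\gamma$. Then each form $\mathsf e_\gamma\,\iota_{\mathcal V_\gamma}\delta\varpi$ is closed, so $\iota_{\mathcal V_\gamma}\delta\varpi=a'_\gamma\,\delta\ln\mathsf e_\gamma$ for a constant $a'_\gamma$. In components,
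\begin{equation}\label{comp}
\mathcal V_\gamma(\nu)=a'_\gamma\,\mathbf n,\qquad\mathcal V_\gamma(\rho)=a'_\gamma\,\mathbf m,\qquad\mathcal V_\gamma(\mathsf l)=a'_\gamma Z_\gamma .
\end{equation}
By Cartan's formula, the Lie derivative of $\varpi$ along $\mathcal V$ is $\delta f$, where
$$
f=\sum_\gamma a'_\gamma\,\mathsf e_\gamma\,\big(1+tZ_\gamma-2\pi\ii\,\mathbf n\cdot\rho\big).
$$
Thus $\exp(\mathcal V+f)=e^{\Lambda}\phi^*$, where $\Lambda=\int_0^1e^{r\mathcal V}f\,\dd r$ satisfies $\delta\Lambda=\phi^*\varpi-\varpi$. The series $\Lambda$ converges, since it is obtained by integrating the convergent series $(\phi^*\varpi-\varpi)(\partial_t)$ term by term from $t=\infty$. Both $\Lambda$ and the logarithm in \eqref{exact} tend to $0$ as $t\to\infty$, so they are equal. We obtain
$$
\mathsf s_{\theta'}\tau=e^\Lambda\,\phi^*\mathsf s_\theta\tau=\exp\Big\{\sum_\gamma a'_\gamma\,\mathsf e_\gamma\big(1+tZ_\gamma+\mathbf m\cdot\partial_\rho+\mathbf n\cdot(\partial_\nu-2\pi\ii\rho)\big)\Big\}\,\mathsf s_\theta\tau .
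$$
The identity extends across $\{\tau_0=0\}$ by analytic continuation. Its expansion by total charge is a rearrangement of the Taylor expansion of the middle expression in $\Lambda$ and $\phi-\mathrm{id}$, so it converges absolutely.

The transform \eqref{tau} takes the operators $2\pi\ii\nu$, $\partial_\nu$ and $e^{-\widehat\gamma}$ to $\partial_\rho$, $\partial_\nu-2\pi\ii\rho$ and $(-1)^{\mathbf m\cdot\mathbf n}\mathsf e_\gamma$. Applying \eqref{fourier}, we get the theorem with $a_\gamma=(-1)^{\mathbf m\cdot\mathbf n}a'_\gamma$.\qed

\subsection{Proof of Theorem~\ref{thC}}
We show that one set of flat connections serves for all $q$ near $q_0$. Choose compactly supported diffeomorphisms of $V$, close to the identity and given by translations on the $U_b''$, which carry the branch values at $q_0$ to those at $q$. They lift to the curves. So we may regard $x_q$ and $y_q$ as defined on the surface at $q_0$, where $x_q-x$ and $y_q-y$ are single-valued. Integration by parts gives
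$$
Z_s(q)-Z_s(q_0)=\int_s\beta_q+(x_q-x)\int_s\dd y,\qquad\beta_q=(y_q-y)\,\dd x_q-(x_q-x)\,\dd y .
$$
The form $\beta_q$ is closed, and it tends to $0$ uniformly as $q\to q_0$ by the assumption at the punctures. It is thus a small combination of the forms $\beta$ defining $\ell$, plus the differential of a function with small gradient. Hence
$$
|Z_s(q)-Z_s(q_0)|\le o(1)\,\big(1+\ell(s)+\langle X\rangle\big).
$$
After halving $\epsilon$, the $A_j$, $g_j-1$, $Dg_j$ and $v_j$ built at $q_0$ are therefore small for the weights at $q$. The $N_k$ do not depend on $q$, and the angular cut-offs remain inside the overlaps of the sectors. Equation \eqref{gauge} does not involve the actions. Sections~\ref{S4} and~\ref{S5} use nothing else about these data. So we may take $\epsilon_0$, and the $(\nu,\rho)$-components of the vectors $v_{j,\gamma}$, independent of $q$.

The $\mathsf e_\gamma$ depend on $u$ only through $(\nu,\rho)$. Therefore Lemma~\ref{split} and \S~\ref{prB} compute the $(\nu,\rho)$-components of $\mathcal V_\gamma$ from those of the $v_j$, and from the signs of the imaginary parts of certain $e^{-\ii\theta}Z_{\gamma'}$ and $e^{-\ii\theta'}Z_{\gamma'}$. A term of charge $\gamma'$ produced from initial charges $\gamma_1,\dots,\gamma_n$ satisfies $\re(t_jZ_{\gamma'})\ge\epsilon_0R\sum\|\gamma_i\|$ at the corner where it is used. For $\|\gamma\|\le L$, only finitely many signs are thus involved. They are locally constant in $(q,\theta,\theta')$, since $\theta_0$ and $\theta_0'$ are regular. We choose $\vartheta_0$ so that no ray $\vartheta_j$ bounds either half-plane; the set of rays used is then locally constant too.

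For $(\mathbf m,\mathbf n)\ne0$, define $a_\gamma'$ as the coefficient of the orthogonal projection of $(\mathcal V_\gamma(\nu),\mathcal V_\gamma(\rho))$ on $(\mathbf n,\mathbf m)$. This agrees with \eqref{comp} after grouping, and it is locally constant.\qed

\section{Toric Calabi--Yau threefolds}\label{S7}

\subsection{Mirror curves}
Let $\mathcal X$ be a smooth semi-projective toric Calabi--Yau threefold. Its mirror curve is $\{H_q(X_0,Y)=0\}\subset(\C^*)^2$, where the Newton polygon of $H_q$ is the toric polygon of $\mathcal X$. The curve is \emph{non-degenerate} if it is smooth and the polynomials attached to the edges have simple roots. This holds for generic $q$, and for all $q$ with small non-zero entries. A framing $f\in\Z$ defines $X=X_0Y^f$.

\begin{lemma}
A non-degenerate mirror curve is admissible for all but finitely many framings.
\end{lemma}

\begin{proof}
Outside a finite set of framings, $X$ has a zero or a pole at every point at infinity of the curve, and $-f$ is a regular value of $\dd\ln X_0/\dd\ln Y$. This gives (H1). As $X\to0$ or $\infty$, the branches behave like $Y_i\sim c_iX^{r_i}$. The pairs $(c_i,r_i)$ are distinct, because the edge polynomials have simple roots. So the ratios $Y_i/Y_j$ stay away from $1$, which gives (H2).
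\end{proof}

\subsection{Gromov--Witten potentials}
Let $F_g^{\mathcal X}$ be the genus $g$ Gromov--Witten potential. The remodeling theorem \cite{EO2,FLZ} states that $F_g^{\mathcal X}=(-1)^{g-1}F_g$ for $g\ge2$ under the mirror map, for a generic framing and the large radius choice of $\mathfrak A$-cycles. The topological string free energy $\sum_{g\ge2}g_s^{2g-2}F_g^{\mathcal X}$ is thus the series $F$ at $t=\ii/g_s$.

\begin{corollary}\label{toric}
At every point of the moduli space where the mirror curve is non-degenerate, the topological string free energy of $\mathcal X$ is Borel summable in almost every direction. Its Borel transform in $g_s$ is endlessly continuable, with singularities among the $\ii Z_\gamma$. The Borel sums of the partition function in two regular directions are related by Theorem~\ref{thB}. The Stokes constants obey Theorem~\ref{thC} wherever the number of branch values is locally constant. The same holds in every frame defined by an integral symplectic basis of cycles.
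\end{corollary}

For instance, the mirror curve of local $\mathbb P^2$ is $1+X_0+Y+q/(X_0Y)=0$. The corollary applies for all $q\ne0,-1/27$, and $\Gamma$ has rank $3$. This is the geometry studied numerically in \cite{CESV,GM,DK}.

\end{document}
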